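\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,amscd,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sQ}{\mathscr Q}
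\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pa}{\pi_{\mathrm{alg}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Rep}{\mathrm{Rep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{$p$-adic Hodge parameters of crystabelline representations\\ with arbitrary Frobenius}
\author{Claude}
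\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To every $n$-dimensional crystabelline representation $\rho$ of the absolute Galois group of $\Q_p$ with distinct Hodge--Tate weights, we attach an explicit finite length locally analytic representation $\pi(\rho)$ of $\GL_n(\Q_p)$ which determines $\rho$. There is no condition on the Frobenius or on the Hodge filtration. For automorphic $\rho$, we prove that $\pi(\rho')$ embeds in the Hecke eigenspace of $\rho$ if and only if $\rho'\cong\rho$.
\end{abstract}

\tableofcontents

\section{Introduction}

Once its Frobenius and its weights are fixed, a two-dimensional crystalline representation of $\mathrm{Gal}_{\Q_p}$ has finitely many possibilities. From dimension three on, the Hodge filtration moves in continuous families, and the $p$-adic Langlands program has to account for these parameters. Ding found them in a locally analytic representation of $\GL_3(\Q_p)$ \cite{D1}, and then of $\GL_n(\Q_p)$ \cite{D2}, under two assumptions: all refinements are non-critical, and the Frobenius eigenvalues satisfy $\alpha_j/\alpha_k\neq 1,p$ for $j\ne k$. Breuil and Ding \cite{BD} removed the first assumption, with a partial local-global compatibility. The second one is built into these constructions, whose constituents are indexed by subsets of a basis of eigenvectors. In this paper we remove both.

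Let $n\geq 2$. For each $n$-dimensional crystabelline representation $\rho$ of $\mathrm{Gal}_{\Q_p}$ with distinct Hodge--Tate weights, over a large enough $p$-adic field $E$, we define in \S\ref{Scorr} a finite length locally analytic representation $\pi(\rho)$ of $G=\GL_n(\Q_p)$.

\begin{theorem}\label{Tmain}
Let $\rho$, $\rho'$ be $n$-dimensional crystabelline representations of $\mathrm{Gal}_{\Q_p}$, each with distinct Hodge--Tate weights.

(1) (Local correspondence) $\pi(\rho)\cong\pi(\rho')$ if and only if $\rho\cong\rho'$.

(2) (Local-global compatibility) Suppose that $\rho$ comes from an automorphic representation in the setting of \cite{CEGGPS}, and let $\widehat\pi(\rho)$ be the corresponding Hecke eigenspace of completed cohomology. Then
\[
\pi(\rho')\hookrightarrow\widehat\pi(\rho)\quad\text{if and only if}\quad \rho'\cong\rho .
\]
\end{theorem}

\begin{remark}\label{Rintro}
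(1) Let $\phi_1,\dots,\phi_n$ be the smooth characters of $\Q_p^\times$ occurring in the Weil--Deligne representation of $\rho$. We prove (2) more generally for the eigenspaces $\Pi_\infty[\fm]$ of the patched representation of \cite{CEGGPS} which contain the expected locally algebraic vectors, provided that $\phi_j\neq\phi_k|\cdot|$ for all $j,k$ (Theorem \ref{Tlg}). Every automorphic $\rho$ satisfies this condition.

(2) For crystalline $\rho$ with $\alpha_j/\alpha_k\neq1,p$, our construction follows that of \cite{BD}. There a direct summand of the representation is shown to embed. The embedding of the whole is \cite[Conj.~1.4]{BD}, and the ``only if'' direction is stated as an expectation. So (2) goes beyond \cite{BD} in that case too, although \cite{BD} works in a more general global setting, with multiplicities. Potentially crystalline and semi-stable representations are studied in \cite{He1,He2}.

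(3) The Frobenius need not be semisimple. For instance, for $n=3$ and a single Jordan block there is a one-parameter family of Hodge filtrations, and the $\pi(\rho)$ separate its members. When the Frobenius is semisimple with repeated eigenvalues, companion constituents can occur several times in the socle of $\widehat\pi(\rho)$. We compute these multiplicities for simple reflections (Corollary \ref{Crep}).

(4) We prove nothing for irregular weights or for fields other than $\Q_p$. If $\phi_j=\phi_k|\cdot|$ for some $j,k$, then $\pi(\rho)$ is defined and determines $\rho$, but we do not prove that it embeds in $\Pi_\infty$ at such (non-automorphic) points.
\end{remark}

We describe the construction, assuming for simplicity that $\phi_j\neq\phi_k|\cdot|$. Let $D$ be the Weil--Deligne representation of $\rho$, $H_\bullet$ its Hodge flag, and $\pa$ the associated locally algebraic representation. For $1\le i\le n-1$, the space
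\[
\Lambda_i=\Hom_E\big(\det(D/H_i),\textstyle\bigwedge^iD\big)
\]
is a module over the completed Bernstein centre $\cZ_i$ of $\GL_i\times\GL_{n-i}$. This module replaces the basis of eigenvectors. By parabolic induction we define exact functors $\sA\subset\sQ_i\subset\wt\sQ_i$ from finite length $\cZ_i$-modules to representations of $G$, with $\sA(\Lambda_i)=\pa\otimes\Lambda_i$ and $\wt\sQ_i/\sQ_i\cong\sA$. Put $\sC_i=\sQ_i/\sA$. The Hodge flag gives linear maps $p_i:\Lambda_i\to E$ and $\mu:\bigoplus_i\Lambda_i\to\End_E(D)$. We push out $\bigoplus_i\wt\sQ_i(\Lambda_i)$ along $\sum p_i$ and pull it back to $\Ker\mu$. The result is $\pi(\rho)$. It has a filtration with graded pieces
\[
\pa,\qquad \bigoplus_{i=1}^{n-1}\sC_i(\Lambda_i),\qquad \pa\otimes_E\Ker\mu .
\]
The locally algebraic constituents outside the socle were discovered in \cite{HHS,D1}. The role of exterior powers goes back to \cite{Br2}, and the map $\mu$ is, in dual form, the one of \cite{BD}.

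The main step towards local-global compatibility is that completed cohomology contains the exterior powers of $D$, with their module structure.

\begin{theorem}\label{Trep}
In the situation of Theorem \ref{Tmain}(2), there is an isomorphism
\[
\Hom_G\big(\sQ_i(\Lambda),\widehat\pi(\rho)\big)\cong\Hom_{\cZ_i}(\Lambda,\Lambda_i),
\]
functorial in the finite length $\cZ_i$-module $\Lambda$.
\end{theorem}

With repeated eigenvalues, the refinements of $\rho$ can be non-reduced or form a variety of positive dimension, and the local model of \cite{BHS2} does not apply. We first extend the crystalline Frobenius to an operator on all deformations of $\rho$. Where this operator is cyclic, patched modules are governed by the usual Steinberg variety. They are Cohen--Macaulay by \cite{HHS}, hence determined by this open set. In this way the patched module attached to $\sC_i$ becomes the space of sections of a line bundle on a small resolution of a conormal variety. We identify the restriction of this line bundle to the zero section, by comparing with two neighbouring constituents, and conclude with a vanishing lemma. Theorem \ref{Tmain}(2) then follows, as in \cite{D2}, by mapping a universal extension to a first order thickening of the eigenspace.

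\section{Hodge filtration and deformations}\label{SGal}

The field $E$ is enlarged when needed, $\log p=0$, and the cyclotomic character has Hodge--Tate weight $1$. We write $\cR$ for the Robba ring over $E$. For a finite dimensional continuous representation $U$ of $\Q_p^\times$, $U\otimes_E\cR[1/t]$ is a $(\varphi,\Gamma)$-module over $\cR[1/t]$, with $\varphi$ and $\Gamma$ acting on $U$ through $p$ and $\Z_p^\times$.

\subsection{Hodge filtration and exterior powers}\label{SHodge}

Let $\rho$ be crystabelline of weights $h_1>\dots>h_n$. Its Weil--Deligne representation $D$, which we do not semisimplify, is a smooth representation of $\Q_p^\times$. It is normalized by $D_{\mathrm{rig}}(\rho)[1/t]\cong D\otimes\cR[1/t]$ (cf.\ \cite{Be}). The Hodge filtration is a flag $D=H_0\supset H_1\supset\dots\supset H_n=0$, with $H_{j-1}/H_j$ corresponding to $h_j$. The weights and the isomorphism class of $(D,H_\bullet)$ determine $\rho$. Let $\fb_H\subset\End_E(D)$ be the stabilizer of the flag.

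Let $\phi_1,\dots,\phi_n$ be the Jordan--H\"older factors of $D$. Choose $\Phi\in[p]+E[\Z_p^\times]\subset E[\Q_p^\times]$ taking different values on different characters among the $\phi_j$. For crystalline $\rho$ one can take $\Phi=[p]$, the Frobenius. A finite dimensional smooth representation of $\Q_p^\times$ with factors among the $\phi_j$ is then the same as a vector space with an operator $\Phi$ whose eigenvalues are among the $\phi_j(\Phi)$.

Let $T\subset G$ be the diagonal torus. Let $\cZ_T$ be the product, over the distinct orderings $\underline\phi'$ of $(\phi_1,\dots,\phi_n)$, of the rings of smooth deformations of the character $\underline\phi'$ of $T$. The values $u_1,\dots,u_n$ of the universal characters on $\Phi$ are coordinates on each factor. Put
\[
\cZ=\cZ_T^{S_n}\ \subset\ \cZ_i=\cZ_T^{S_i\times S_{n-i}}\ \subset\ \cZ_T\qquad(1\le i\le n-1).
\]
These extensions are finite and faithfully flat, and $\cZ$ is local. The $\cZ$-algebra $\cZ_i$ is universal for factorizations $\prod_j(u-u_j)=f(u)g(u)$ into monic polynomials of degrees $i$ and $n-i$.

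Let $f(u)$ act on $\bigwedge^iD$ by $\bigwedge^i(u-\Phi)$, and let $g(u)$ act by the adjoint of $\bigwedge^{n-i}(u-\Phi)$ for the wedge pairing. The coefficients of these operators commute, and their product is $\det(u-\Phi)$: both are polynomial identities in $\Phi$, evident for diagonalizable matrices. Hence
\[
\Lambda_i=\Hom_E\big(\det(D/H_i),\textstyle\bigwedge^iD\big)
\]
is a $\cZ_i$-module, killed by the maximal ideal of $\cZ$. If $F\subset D$ is $\Phi$-stable of dimension $i$, then $f$ and $g$ act on the line $\det F$ by the characteristic polynomials of $\Phi$ on $F$ and on $D/F$.

The projection $\bigwedge^iD\to\det(D/H_i)$ gives $p_i:\Lambda_i\to E$. The Lie algebra $\End_E(D)$ acts on $\Lambda_i$ through $\bigwedge^iD$. Define $\mu_i:\Lambda_i\to\End_E(D)$ by
\[
\tr\big(a\,\mu_i(x)\big)=p_i(ax)\qquad(a\in\End_E(D)).
\]
If $F\oplus H_i=D$ and $x$ has image $\det F$, then
\begin{equation}\label{Eproj}
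\mu_i(x)=p_i(x)\pr_F,
\end{equation}
where $\pr_F$ is the projector onto $F$ with kernel $H_i$. Such $x$ span $\Lambda_i$. So the image of $\mu_i$ is the space $\mathfrak r_i$ of endomorphisms that kill $H_i$ and act by a scalar on $D/H_i$. Put
\[
\mu=\sum_i\mu_i:\bigoplus_{i=1}^{n-1}\Lambda_i\lra\fb_H,\qquad \cK=\Ker\mu .
\]
The image of $\mu$ is the hyperplane of elements killing $H_{n-1}$, so $\dim\cK=2^n-1-\frac{n(n+1)}2$.

\begin{lemma}\label{Lrec}
Let $(D',H'_\bullet)$ be a second pair with the same Jordan--H\"older factors. Suppose there are $\cZ_i$-linear isomorphisms $\gamma_i:\Lambda_i'\to\Lambda_i$ with $p_i\gamma_i=p_i'$ and $(\oplus\gamma_i)(\cK')\subset\cK$. Then $(D',H'_\bullet)\cong(D,H_\bullet)$.
\end{lemma}
\begin{proof}
By dimensions, $(\oplus\gamma_i)(\cK')=\cK$. A basis of $D/H_1$ identifies $\Lambda_1$ with $D$, the element $u_1\in\cZ_1$ with $\Phi$, and $\Ker p_1$ with $H_1$. The map $\mu_1$ is the inclusion of $\Hom(D/H_1,D)=\mathfrak r_1$ in $\End_E(D)$. For $i\geq2$ we have $\mathfrak r_1\cap\mathfrak r_i=\Hom(D/H_1,H_i)$. Thus $H_i$ is the projection to $\Lambda_1$ of $\cK\cap(\Lambda_1\oplus\Lambda_i)$, and $\gamma_1$ is the required isomorphism.
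\end{proof}

\subsection{The Frobenius of a deformation}

In the rest of \S\ref{SGal} and in \S\ref{SLG}, but not in \S\ref{SRep}, we assume:

\begin{hypothesis}\label{H}
$\phi_j\neq\phi_k|\cdot|$ for all $j,k$.
\end{hypothesis}

Let $\cT$ be the category of $(\varphi,\Gamma)$-modules over $\cR[1/t]$ which are successive extensions of the $\phi_j\otimes\cR[1/t]$. By \cite[\S\S3.1, 3.3]{BHS2}, $\omega=D_{\mathrm{pdR}}\circ W_{\mathrm{dR}}$ is an exact functor from $\cT$ to $E$-vector spaces which preserves ranks. It carries a nilpotent endomorphism $\nu$, which vanishes exactly on de Rham objects.

A continuous representation $U$ with factors among the $\phi_j$ can be written uniquely as $U^{\mathrm{sm}}\cdot\exp(\kappa\log)$, with $U^{\mathrm{sm}}$ smooth and $\kappa$ a nilpotent endomorphism of $U^{\mathrm{sm}}$. We fix the sign of $\nu$ so that on $\omega(U\otimes\cR[1/t])$ it is induced by $\kappa$.

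\begin{lemma}\label{LPhi}
The functor $\omega$ has an endomorphism $\Phi$ which, on each $\omega(U\otimes\cR[1/t])$, is induced by the action of $\Phi$ on $U^{\mathrm{sm}}$.
\end{lemma}
\begin{proof}
The objects $\phi_j\otimes\cR[1/t]$ have endomorphism ring $E$, and there are no non-zero maps between those attached to different characters. By induction on the rank, $\cT$ is abelian and these are its simple objects.

The functor $U\mapsto U\otimes\cR[1/t]$ is exact and bijective on simple objects. It is injective on $\Ext^1$ between them. Indeed, different characters have no extensions. For a self-extension $\phi\cdot(1+\epsilon(a\,\mathrm{val}+b\log))$, one recovers $b$ from $\nu$, and if $b=0$ one recovers $a$ from the crystalline Frobenius. By d\'evissage the functor is fully faithful, and its essential image $\cT'$ is stable under subquotients.

Through $\omega$, $\cT$ is the category of finite dimensional comodules over a coalgebra, and $\cT'$ corresponds to a subcoalgebra. Dually, $\End(\omega)\to\End(\omega|_{\cT'})$ is surjective.
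\end{proof}

Fix such a $\Phi$. Let $R$ be a formal power series ring over the framed deformation ring of $\rho$ on artinian local $E$-algebras. Apply $\omega(D_{\mathrm{rig}}(-)[1/t])$ over the artinian quotients of $R$, and pass to the limit. We get a free $R$-module $D_R$ deforming $D$, with two operators $\Phi$ and $\nu$, which need not commute. It has a $\nu$-stable Hodge flag of direct summands. If $\nu_j$ is the eigenvalue of $\nu$ on $H_{j-1}/H_j$, then the Sen weights are the $h_j+\nu_j$ (\cite[\S\S3.2, 3.7]{BHS2}).

Let $I\subset R$ be the ideal generated by the entries of $\nu$, and put $R_0=R/I$. This is the ring of de Rham deformations, which are crystabelline by Hypothesis \ref{H}.

\begin{proposition}\label{Psmooth}
There is an isomorphism $D_R\cong D\otimes_ER$, respecting the Hodge flags, for which $R$ is a formal power series ring over the completed local ring of $\End_E(D)\times\fb_H$ at $(\Phi,0)$. In particular $(\Phi,\nu):\Spec R\to\End_E(D)\times\fb_H$ is a regular morphism.
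\end{proposition}
\begin{proof}
Hypothesis \ref{H} gives $H^2(\ad\rho)=0$ and $H^1_g(\ad\rho)=H^1_f(\ad\rho)$. So $R$ is formally smooth of dimension at least $2n^2$, and it suffices to make the tangent map surjective.

The map $\nu:H^1(\ad\rho)\to\fb_H$ has kernel $H^1_f(\ad\rho)$, of codimension $n^2-\frac{n(n-1)}2=\dim\fb_H$. Hence it is onto. Every first order deformation of $\Phi$ with constant flag comes from a class in $H^1_f$, because weak admissibility is stable under extensions. So, for any trivialization, the tangent map is onto modulo $[\fb_H,\Phi]\times0$. Changing the trivialization adds to the tangent map an arbitrary linear map with values in $[\fb_H,\Phi]\times0$. Since $\dim R\geq n^2+\dim\fb_H$, some choice makes it surjective.
\end{proof}

We fix this trivialization. The characteristic polynomial of $\Phi$ gives a map $\cZ\to R$, and we put
\[
R_T=\cZ_T\otimes_\cZ R,\qquad R_i=\cZ_i\otimes_\cZ R.
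\]
The formulas of \S\ref{SHodge} make $\bL_i=\Lambda_i\otimes_ER_0$ and its $R_0$-dual $\bL_i^*$ into $R_i$-modules.

\subsection{Conormal varieties}\label{Sgeo}

Let $\Fl$ be the variety of flags $F_1\subset\dots\subset F_n=D$. For $w\in S_n$, let $C_w$ be the Schubert cell on which the filtration induced by $H_\bullet$ on $F_j/F_{j-1}$ jumps at $H_{w^{-1}(j)-1}/H_{w^{-1}(j)}$. Its codimension is the length $\lg(w)$. Let $Z_w$ be its closure.

Let $X_w\subset\Fl\times\fb_H$ be the closure of the set of $(F_\bullet,\nu)$ with $F_\bullet\in C_w$ stable by $\nu$. Let $\kappa_j$ be the eigenvalue of $\nu$ on $F_j/F_{j-1}$, and let $\overline X_w\subset X_w$ be the subscheme $\kappa=0$. Let $Y_w\subset\overline X_w$ be the closure of the conormal bundle of $C_w$. It contains $Z_w$ as its zero section. Write $M(w)$ and $L(w)$ for the Verma module and the simple module of highest weight $w\cdot\lambda$, where
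\[
\lambda=(h_1,h_2+1,\dots,h_n+n-1).
\]
We use the following known facts.
\begin{itemize}
\item[(G1)] $X_w$ is normal and Cohen--Macaulay, $\kappa$ is flat on it, and the cycle of $\overline X_w$ is $\sum_y[M(w):L(y)]\,\mathrm{CC}(y)$. Here $\mathrm{CC}(y)$ is the characteristic cycle of the intersection complex of $Z_y$ (\cite[\S\S2.3, 2.4]{BHS2}).
\item[(G2)] If $Z_y$ is the preimage of a Schubert variety in a Grassmannian, then $\mathrm{CC}(y)=[Y_y]$ (\cite{BFL}).
\item[(G3)] Let $w\le y$ with $r=\lg(y)-\lg(w)\le2$. Over a neighbourhood of a point of $C_y$, $X_w$ is smooth, and $\overline X_w$ is given by $x_k\xi_k=0$ ($1\le k\le r$) in a smooth variety on which the $x_k,\xi_k$ are part of a system of coordinates. Its components are the $Y_{y'}$ with $w\le y'\le y$, and $Y_w$ is given by $\xi_k=0$ for all $k$.
\end{itemize}
For (G3) (cf.\ \cite[\S4.1]{BHS2}), recall that near $C_y$ the variety $Z_w$ is smooth and $Z_w\setminus C_w$ is a normal crossings divisor $x_1\cdots x_r=0$. Its branches are the $Z_{s_{\beta_k}w}$, for distinct positive roots $\beta_k$. Over $C_w$ the fibres of $\kappa$ are twisted conormal bundles, and by Chevalley's formula the twist has residue $\pm\beta_k(\kappa)$ along $x_k=0$. So $X_w$ has equations $x_k\xi_k=\beta_k(\kappa)$.

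Now fix $i$, and let $\Gr$ be the Grassmannian of $i$-planes $F\subset D$, with $\co(1)=(\det F)^{-1}$. Consider
\[
Z=\{F\cap H_i\neq0\}\ \supset\ Z'=\{F+H_{i-1}\neq D\}\ \supset\ Z''=\{\dim F\cap H_i\geq2\},
\]
of codimensions $1$, $2$, $4$ when non-empty. The divisor $Z$ is the zero locus of $p_i$, and we identify $\co(Z)$ with $\co(1)$. Let $Y_0,Y,Y'\subset\Gr\times\fb_H$ be the conormal varieties of $\Gr,Z,Z'$. Their preimages in $\Fl\times\fb_H$ are $Y_e$, $Y_{s_i}$, $Y_{s_is_{i-1}}$.

Let $\wt Z$ be the variety of triples $(F,\ell,K)$, where $\ell\subset F\cap H_i$ is a line and $K\supset F+H_i$ is a hyperplane. It is smooth, being a Grassmann bundle over the variety of pairs $(\ell,K)$. Put $q=D/K$, and let $\wt Y$ be the total space of the line bundle $\Hom(q,\ell)$ over $\wt Z$. Viewing its elements as endomorphisms $\nu$ of $D$ gives a proper map $\wt Y\to Y$. The ideal $\cJ$ of $\wt Z$ in $\wt Y$ is generated by the entries of $\nu$.

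Let $\Delta\subset\wt Z$ be the preimage of $Z''$. It is empty unless $2\le i\le n-2$, and then it is a Schubert divisor in each fibre of the Grassmann bundle. The map $\wt Y\to Y$ is an isomorphism outside $\Delta$, since $\ell$ and $K$ are determined by $\nu$ if $\nu\neq0$, and by $F$ if $F\notin Z''$. Note that $\Delta$ has codimension two in $\wt Y$.

\begin{lemma}\label{LSegre}
Let $2\le i\le n-2$, and let $\Theta\subset\wt Y$ be defined by $K\supset H_{i-1}$. The following hold over a neighbourhood of the generic point of $Z''$.

(1) $Z'$ and $Y'$ are smooth, $\Delta\to Z''$ is a $\bP^1\times\bP^1$-bundle, and the canonical bundle of $\wt Y$ is trivial.

(2) $\Theta$ is a smooth divisor with trivial normal bundle, and the ideal of $Y'$ generates $\co_{\wt Y}(-\Theta)$ in codimension one.

(3) $\Theta\cap\wt Z$ is the blow-up of $Z'$ along $Z''$, with exceptional divisor $\Theta\cap\Delta$.
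\end{lemma}
\begin{proof}
On such a neighbourhood $F+H_{i-2}=D$, and the entries of the $2\times2$ matrix $x:F\cap H_{i-2}\to H_{i-2}/H_i$ are part of a system of coordinates. The loci $Z$, $Z'$, $Z''$ are defined by the vanishing of $\det x$, of one row of $x$, and of $x$. Up to a smooth factor, $\wt Y$ is the total space of $\co(-1,-1)^{\oplus2}$ over the $\bP^1\times\bP^1$ of pairs $(\ell,K)$, with $x$ in the first summand and $\nu$ in the second. Moreover $\Theta$ is a fibre of the projection to the second $\bP^1$.

This gives everything except the assertion on the ideal of $Y'$. For that, note that $Y'$ consists of the $(F,\nu)$ with $F\in Z'$ and $\nu\in\Hom(D/(F+H_{i-1}),F\cap H_{i-1})$. So $Y\cap Y'=\Theta$ as sets outside $\Delta$. The intersection is generically reduced, because $Z'$ is generically a smooth divisor in the smooth locus of $Z$.
\end{proof}

\paragraph{Pull-back to $R$.}
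Consider the scheme of $\Phi$-stable flags, resp.\ $\Phi$-stable $i$-planes, in $D_R$. It is proper over $\Spec R_T$, resp.\ $\Spec R_i$. The map is an isomorphism over the \emph{cyclic locus}, where $\Phi$ has a cyclic vector, since stable subbundles then correspond to monic factors of the characteristic polynomial. By Proposition \ref{Psmooth}, its map to $\Fl\times\fb_H$, resp.\ $\Gr\times\fb_H$, is regular.

We denote pull-backs along these regular maps by bold letters: $\bX_w$, $\bY_w$, $\bY_0$, $\bZ$, $\wt\bY$, and so on. Pull-back preserves codimensions, and the properties of being reduced, normal, Cohen--Macaulay or regular. The non-cyclic matrices in a parabolic subalgebra have codimension at least two. Hence, in each of these schemes, \emph{all points of codimension at most one are cyclic}.

\subsection{A vanishing lemma}

\begin{lemma}\label{Lvan}
(1) We have $H^0(\bY_0,\co)=R_i/I$. The map $l\mapsto l/p_i$ is an isomorphism of $R_i$-modules $\bL_i^*\to H^0(\bY_0,\co(\bZ))$.

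(2) For $m\geq0$ we have $H^1(\wt\bZ,\co(1)\otimes\cJ^m/\cJ^{m+1})=0$. The corresponding $H^0$ is spanned by the products of elements of $\bL_i^*$ with monomials of degree $m$ in the entries of $\nu$.
\end{lemma}
\begin{proof}
We use Koszul complexes and Bott's theorem, as in \cite[Ch.~4, 5]{We}. We first claim that, for a partition $\alpha=(\alpha_1\geq\dots\geq\alpha_i\geq0)$,
\begin{equation}\label{EBott}
H^{>0}(\bY_0,S_\alpha F^*)=0,\qquad\text{and}\quad S_\alpha D^*\otimes R_0\twoheadrightarrow H^0(\bY_0,S_\alpha F^*)\ \text{ if }\alpha_i\geq1 .
\end{equation}
Indeed, $\bY_0$ is the zero locus in $\Gr_{R_0}$ of the regular section $\Phi:F\to D/F$. The $k$-th term of its Koszul complex is $\Omega^k=\bigoplus_{|\beta|=k}S_\beta F\otimes S_{\beta'}(D/F)^*$, where $\beta'$ is the transpose of $\beta$. By the Littlewood--Richardson rule, a summand $S_\theta F^*$ of $S_\alpha F^*\otimes S_\beta F$ satisfies $\theta_{i+1-a}\geq\alpha_i-\beta_a$ for all $a$. By Bott's theorem, $S_\theta F^*\otimes S_{\beta'}(D/F)^*$ can have cohomology on $\Gr$ only in degree
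\[
\#\{(a,b)\ :\ \theta_{i+1-a}+a-1<\beta'_b-b\}.
\]
Such a pair satisfies $\beta_a+\beta_b'-a-b+1>\alpha_i$, so it is a box of $\beta$ of hook length $>\alpha_i$. Hence $H^j(\Gr,\Omega^k\otimes S_\alpha F^*)=0$ for $j>k$, and also for $j=k\geq1$ when $\alpha_i\geq1$. This proves \eqref{EBott}.

(1) The first equality holds on the cyclic locus, and extends because $R_i/I$ is free over the regular ring $R_0$. The second map is $R_i$-linear, by the description of the action of $\cZ_i$ on $\det F$. It is onto by \eqref{EBott}. Its source is free over $R_0$ and both sides have rank $\binom ni$, so it is bijective.

(2) Let $P\to\Gr$ classify a line $\ell\subset F$ and a line quotient $q$ of $D/H_i$. Then $\wt Z\subset P$ is cut out by the vanishing of $\ell\to D/H_i$, and then of $F/\ell\to q$, both of which are regular sections. Use the two Koszul complexes in turn, and pull back to $R_0$. The sheaf $\co(1)\otimes\cJ^m/\cJ^{m+1}=\co(1)\otimes\ell^{-m}\otimes q^m$ on $\wt\bZ$ is then built from direct sums of the bundles
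\[
\cE_{a,b}=\ell^{-(m+1-a)}\otimes\textstyle\bigwedge^{i-1-b}(F/\ell)^*\otimes q^{m-b}\qquad(0\le a\le i,\ 0\le b\le i-1)
\]
on $\mathbf P=P\times_{\Gr}\bY_0$, with $\cE_{a,b}$ in homological degree $a+b$.

As $m-b>-i$, the factor $q^{m-b}$ has no higher cohomology on $\bP^{i-1}$. Apply Bott's theorem on $\bP(F)$ to the other factors. Adding $(i-1,\dots,1,0)$ to the weight $(m+1-a,1^{i-1-b},0^b)$ gives a first entry $m+i-a\geq0$, followed by distinct entries in $[0,i-1]$. So the direct image on $\Gr$ is either zero, or some $S_\alpha F^*$ with $\alpha$ a partition, in degree at most $\max(0,a-1)$. By \eqref{EBott}, $H^j(\mathbf P,\cE_{a,b})=0$ for $j\geq\max(1,a)$.

It follows that our sheaf has no higher cohomology, and that its $H^0$ is a quotient of
\[
H^0(\mathbf P,\cE_{0,0})=H^0(\bY_0,S_{(m+1,1^{i-1})}F^*)\otimes\mathrm{Sym}^m(D/H_i).
\]
By \eqref{EBott}, this is generated over $R_0$ by $\bigwedge^iD^*\otimes\mathrm{Sym}^mD^*\otimes\mathrm{Sym}^m(D/H_i)$. Finally, the sections of $\ell^{-1}\otimes q$ given by $D^*\otimes D/H_i$ are the entries of $\nu$.
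\end{proof}

\section{Locally analytic representations of \texorpdfstring{$\GL_n(\Q_p)$}{GLn(Qp)}}\label{SRep}

In this section the $\phi_j$ are arbitrary.

\subsection{Preliminaries and notation}\label{Sprel}

Let $B=TN$ be the upper triangular Borel subgroup. Let $P_i=G_iN_i\supset B$ be the parabolic subgroup with Levi subgroup $G_i=\GL_i(\Q_p)\times\GL_{n-i}(\Q_p)$. Opposite subgroups carry a minus sign, and $\fg=\mathfrak{gl}_n$. Put $V=L(e)$, and let $V_i$ be the algebraic representation of $G_i$ of highest weight $\lambda$.

Let $\eta=1\boxtimes|\cdot|\boxtimes\dots\boxtimes|\cdot|^{n-1}$. For $L\in\{T,G_i,G\}$, let $\Sm_L$ be the category of finite length smooth representations of $L$ whose constituents occur in the $(\Ind_{B^-\cap L}^L\underline\phi'\eta)^\infty$, where $\underline\phi'$ runs through the orderings of the $\phi_j$. The completed Bernstein centres acting on these categories are $\cZ_T$, $\cZ_i$ and $\cZ$. Call a representation \emph{degenerate} if none of its constituents has a Whittaker model.

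On each Bernstein component, the Whittaker functor is represented by a finitely generated projective object whose endomorphism ring is the Bernstein centre (\cite{BH,Helm}). It therefore identifies the Serre quotient of $\Sm_L$ by the degenerate representations with the category of finite length modules over $\cZ_T$, $\cZ_i$ or $\cZ$. By Rodier's theorem, parabolic induction becomes restriction of scalars.

For $M$ in the parabolic category $\co^{\mathfrak p_i}_{\mathrm{alg}}$ and $\sigma\in\Sm_{G_i}$, write $\cF_i(M,\sigma)=\cF_{P_i^-}^G(M^*,\sigma)$ for the Orlik--Strauch representation, where $M^*$ is the restricted linear dual. It is covariant and exact in both arguments \cite{OS}. Its locally polynomial functions with compact support in the open cell $N_i$ form the $(\fg,P_i)$-module $M\otimes C_c^\infty(N_i,\sigma)$ (\cite[\S4]{Br1}). If $M_i^\vee$ is the dual in $\co$ of $M_i=U(\fg)\otimes_{U(\mathfrak p_i)}V_i$, then $\cF_i(M_i^\vee,\sigma)=(\Ind_{P_i^-}^GV_i\otimes\sigma)^{\an}$.

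The kernel of $M_i\to V$ is generated by a highest weight vector of weight $s_i\cdot\lambda$. So $M_i^\vee$ contains a non-split extension
\[
0\lra V\lra Q_i\lra L(s_i)\lra0,
\]
generated by the line of weight $s_i\cdot\lambda$. Put
\[
\sA(\sigma)=\cF_i(V,\sigma)=V\otimes(\Ind_{P_i^-}^G\sigma)^\infty,\qquad\sQ_i(\sigma)=\cF_i(Q_i,\sigma),\qquad\sC_i(\sigma)=\cF_i(L(s_i),\sigma).
\]
For irreducible $\sigma$, the representation $\sC_i(\sigma)$ is irreducible and not locally algebraic, and it determines $i$ (\cite{OS,Or}).

The functor $\sC_i$ is fully faithful. Indeed, let $V_i'$ be the algebraic representation of $G_i$ of highest weight $s_i\cdot\lambda$. The Hausdorff $N_i^-$-coinvariants of $\sC_i(\sigma)$ are $V_i'\otimes\sigma$ by \cite[\S3.1]{Or}, and $\sC_i(\sigma')\subset(\Ind_{P_i^-}^GV_i'\otimes\sigma')^{\an}$. Now use Frobenius reciprocity.

\subsection{Extensions}

Let $\chi_i:G_i\to(E[\epsilon]/\epsilon^2)^\times$ be the character $(g,g')\mapsto1+\epsilon\log\det g$. Let
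\[
\wt\sQ_i(\sigma)=I_{P_i^-}^G(V_i\otimes\chi_i\otimes\sigma)\ \subset\ \mathscr I=(\Ind_{P_i^-}^GV_i\otimes\chi_i\otimes\sigma)^{\an}
\]
be Emerton's representation \cite{Em2}. It is the closed subrepresentation generated by the locally constant functions with compact support in $N_i$. Let $\mathrm{Pol}$ be the $\fg$-module of polynomial functions from $N_i$ to $V_i\otimes\chi_i$, which is a self-extension of $M_i^\vee$. Let $\wt Q_i\subset\mathrm{Pol}$ be the submodule generated by the constants.

\begin{proposition}\label{Pext}
(1) There are exact sequences, the second one natural in $\sigma$,
\[
0\to Q_i\to\wt Q_i\to V\to0,\qquad 0\to\sQ_i(\sigma)\to\wt\sQ_i(\sigma)\to\sA(\sigma)\to0 .
\]
The injections are multiplication by $\epsilon$, and the surjections are reduction modulo $\epsilon$. In particular $\wt\sQ_i$ is exact.

(2) $\sQ_i(\sigma)$ has no non-zero locally algebraic quotient.

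(3) $\wt\sQ_i(\sigma)/\sA(\sigma)$ has no non-zero locally algebraic subrepresentation.
\end{proposition}
\begin{proof}
(1) Let $v\in\mathrm{Pol}$ be a constant highest weight vector which is non-zero modulo $\epsilon$. Let $e_i,f_i$ be the Chevalley generators, and put $k=\lambda_i-\lambda_{i+1}$. The vector $f_i^{k+1}v$ lies in $\epsilon\mathrm{Pol}\cong M_i^\vee$. It is non-zero, because $e_if_i^{k+1}v=(k+1)\epsilon f_i^kv$. So it generates $\epsilon Q_i$. Modulo $\epsilon Q_i$, the vector $v$ satisfies the defining relations of $V$. This gives the first sequence.

The subspace $V\otimes C_c^\infty(N_i,\sigma)$ generates $\sA(\sigma)$. The subspace $Q_i\otimes C_c^\infty(N_i,\sigma)$ generates $\sQ_i(\sigma)$, as one sees by d\'evissage to the case where $\sC_i(\sigma)$ is irreducible. Hence $\wt\sQ_i(\sigma)$ contains $\epsilon\sQ_i(\sigma)$, and the quotient is killed by the annihilator of $V$ in $U(\fg)$. No constituent of $\epsilon\mathscr I/\epsilon\sQ_i(\sigma)$ is killed by this ideal. So the quotient injects into $\mathscr I/\epsilon\mathscr I$, where its image is $\sA(\sigma)$.

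(2) Since $\Hom_\fg(Q_i,V)=0$, the map to such a quotient kills $Q_i\otimes C_c^\infty(N_i,\sigma)$, which generates $\sQ_i(\sigma)$.

(3) A vector in such a subrepresentation lifts to a function killed by a power of $\mathrm{Lie}(N_i)$, hence locally polynomial on $N_i$. Taking germs at points of $N_i$ gives $\fg$-linear maps from the subrepresentation to $(\mathrm{Pol}/\epsilon V)\otimes\sigma$. These maps vanish, because the weight space of weight $\lambda$ in $\mathrm{Pol}/\epsilon V$ is spanned by $v$, which generates an infinite dimensional module. As $N_i$ is dense in $P_i^-\backslash G$, our functions vanish modulo $\epsilon$. So the subrepresentation lies in $\sC_i(\sigma)$, and is zero.
\end{proof}

Let $\Rep$ be the category of finite length admissible locally analytic representations of $G$. Let $\overline\Rep$ be its quotient by the Serre subcategory generated by the $V\otimes\sigma$ and the $\sC_i(\sigma)$ with $\sigma$ degenerate, in $\Sm_G$ and $\Sm_{G_i}$ respectively. \emph{Under Hypothesis \ref{H} there is no non-zero degenerate $\sigma$, so $\overline\Rep=\Rep$.}

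In general, every object of $\overline\Rep$ has a \emph{minimal} representative, one with no non-zero subobject or quotient in the Serre subcategory. Morphisms between minimal objects are the same in $\Rep$ and in $\overline\Rep$. So the minimal representative is unique up to isomorphism.

By \S\ref{Sprel}, $\sA$, $\sQ_i$, $\sC_i$ and $\wt\sQ_i$ induce exact functors from finite length $\cZ_i$-modules to $\overline\Rep$, which we denote by the same letters. Let $\pa$ be the tensor product of $V$ with the unique non-degenerate irreducible object of $\Sm_G$. If $\Lambda$ is killed by the maximal ideal of $\cZ$, then $\sA(\Lambda)=\pa\otimes_E\Lambda$.

\begin{corollary}\label{Cext}
The functor $\sC_i$ to $\overline\Rep$ is fully faithful. If $\Lambda$ is killed by the maximal ideal of $\cZ$, the connecting maps
\[
\Hom_E(\Lambda,E)\lra\Ext^1_{\overline\Rep}(\sC_i(\Lambda),\pa),\qquad\Lambda\lra\Ext^1_{\overline\Rep}(\pa,\sC_i(\Lambda))
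\]
defined by $\sQ_i(\Lambda)$ and by $\wt\sQ_i(\Lambda)/\sA(\Lambda)$ are injective, and natural in $\Lambda$.
\end{corollary}
\begin{proof}
On $\Sm_{G_i}$ the functor $\sC_i$ is exact and fully faithful, and it preserves irreducibility. So it preserves socles and cosocles, hence minimal objects. This gives the first assertion. The second follows from
\begin{equation}\label{Ehom}
\Hom_{\overline\Rep}(\sQ_i(\Lambda),\pa)=0=\Hom_{\overline\Rep}(\pa,\wt\sQ_i(\Lambda)/\sA(\Lambda)).
\end{equation}
To prove \eqref{Ehom}, we may assume that $\Lambda$ corresponds to an irreducible non-degenerate $\sigma$. The constituents of $\wt\sQ_i(\sigma)$ in the Serre subcategory are then locally algebraic. By Proposition \ref{Pext}(2),(3), both groups can be computed in $\Rep$, where they vanish.
\end{proof}

\subsection{The crystabelline correspondence}\label{Scorr}

In $\overline\Rep$, let $\wt\pi(\rho)$ be the push-out of $\bigoplus_{i=1}^{n-1}\wt\sQ_i(\Lambda_i)$ along
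\[
\sum_i\mathrm{id}\otimes p_i:\ \bigoplus_i\sA(\Lambda_i)=\bigoplus_i\pa\otimes\Lambda_i\lra\pa .
\]
Let $\pi_1(\rho)\subset\wt\pi(\rho)$ be the image of $\bigoplus_i\sQ_i(\Lambda_i)$. Thus
\[
\pi_1(\rho)/\pa=\bigoplus_i\sC_i(\Lambda_i),\qquad\wt\pi(\rho)/\pi_1(\rho)=\pa\otimes\bigoplus_i\Lambda_i .
\]
We define $\pi(\rho)$ to be the minimal representative of the preimage of $\pa\otimes\cK$ in $\wt\pi(\rho)$. It contains $\pa$ as a subrepresentation.

\begin{proof}[Proof of Theorem \ref{Tmain}(1)]
The construction depends only on the isomorphism class of $\rho$. Conversely, suppose $\pi(\rho')\cong\pi(\rho)$. The locally algebraic constituents show that $\rho$ and $\rho'$ have the same weights and the same $\phi_j$, so we can work in a single category $\overline\Rep$.

By \eqref{Ehom}, $\pi(\rho)$ has only one subobject isomorphic to $\pa$. Moreover $\pi_1(\rho)/\pa$ is the largest subobject of $\pi(\rho)/\pa$ without $\pa$ as a constituent. So the isomorphism respects the three-step filtrations. After scaling, it is the identity on $\pa$. By Corollary \ref{Cext}, it is given on the middle piece by $\cZ_i$-linear isomorphisms $\gamma_i:\Lambda_i'\to\Lambda_i$. On the top piece it is given by a linear map $\gamma:\cK'\to\cK$.

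The class of the extension $\pi_1(\rho)$ is the image of $(p_i)_i$ under the first connecting map of Corollary \ref{Cext}. Hence $p_i\gamma_i=p_i'$. The class of $\pi(\rho)/\pa$ is the restriction to $\cK$ of the sum of the second connecting maps. Hence $\gamma$ is the restriction of $\oplus\gamma_i$. Lemma \ref{Lrec} now gives $\rho'\cong\rho$.
\end{proof}

\section{Local-global compatibility}\label{SLG}

\subsection{Patched modules}

Let $\Pi_\infty$ be the patched Banach representation of \cite{CEGGPS} for $\GL_n(\Q_p)$, where $p\nmid2n$, with its action of $R_\infty$. Let $\fm$ be a maximal ideal of $R_\infty[1/p]$ with residue field $E$ and local Galois representation $\rho$. We assume Hypothesis \ref{H}, and that $\pa$ embeds in $\Pi_\infty[\fm]$.

The other local deformation rings in $R_\infty$ have regular generic fibres. So the completion $R$ of $R_\infty[1/p]$ at $\fm$ is a ring as in \S\ref{SGal}. Put
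\[
\Pi=\bigcup_k\Pi_\infty[\fm^k]^{\an}.
\]
For finitely generated modules over our complete rings, $(-)^\vee$ denotes the continuous $E$-dual. For a finite length module $\Lambda$ over $\cZ_T$ or $\cZ_i$, let $\sigma_\Lambda$ be the corresponding smooth representation.

By \cite[Lem.~4.17, Lem.~4.18, Thm.~4.19, Thm.~4.35]{CEGGPS}, the locally algebraic vectors of $\Pi[\fm]$ are isomorphic to $\pa$. By the same results, the patched module of the $\GL_n(\Z_p)$-type of $\pa$, completed at $\fm$, is free of rank one over $R_0$, and $\cZ$ acts on it through $\cZ\to R_0$. The smooth type occurs once in the only irreducible object of $\Sm_G$, so on $\Sm_G$ it defines a functor isomorphic to the Whittaker functor. After choosing a basis we obtain
\begin{equation}\label{Ealg}
\Hom_G(\sA(\Lambda),\Pi)=(\Lambda\otimes_\cZ R_0)^\vee .
\end{equation}
Let $\iota_0:\pa\hookrightarrow\Pi[\fm]$ correspond to the reduction map $R_0\to E$.

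Let $M$ be a finite length $\fg$-module with constituents among the $L(w)$. The nilpotent parts $\kappa_1,\dots,\kappa_n$ of the action of the standard basis of $\mathrm{Lie}(T)$ commute with $\fg$. We integrate the action of $\fb$ to $B$ by letting $T$ act on the generalized weight space of weight $\lambda'$ by $z^{\lambda'}\exp(\sum_j\kappa_j\log z_j)$. Define an $R\widehat\otimes\cZ_T$-module $\cM(M)$ by
\begin{equation}\label{EdefM}
\Hom_{(\fg,B)}\big(M\otimes C_c^\infty(N,\sigma_\Lambda),\Pi\big)=(\Lambda\otimes_{\cZ_T}\cM(M))^\vee .
\end{equation}
By \cite[Thm.~3.5.6]{Em1}, it is dual to a sum of generalized eigenspaces in the Jacquet--Emerton module of $\Hom_\fg(M,\Pi)$. So it is a sum of completed stalks of the sheaf attached to $M$ in \cite[\S3]{HHS}. We use the following result of \emph{loc.\ cit.}
\begin{itemize}
\item[(P)] The functor $\cM$ is exact. Its non-zero values are finitely generated Cohen--Macaulay modules, all of the same dimension.
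\end{itemize}

If $M$ is locally $\mathfrak p_i$-finite, define an $R\widehat\otimes\cZ_i$-module $\cM_i(M)$ by \eqref{EdefM} with $P_i$, $N_i$, $\cZ_i$ in place of $B$, $N$, $\cZ_T$. Transitivity of Jacquet--Emerton functors \cite[Thm.~5.3]{HL} and Bernstein's second adjointness for $G_i$ give
\[
\cM(M)\cong\cZ_T\otimes_{\cZ_i}\cM_i(M).
\]
So (P) also holds for $\cM_i$.

Each $\Pi_\infty[\fm^k]^{\an}$ is very strongly admissible. For such a target, restriction to $M\otimes C_c^\infty(N_i,\sigma)$ identifies $G$-maps from $\cF_i(M,\sigma)$ with $(\fg,P_i)$-maps, by \cite[Prop.~4.2]{Br1}. The same holds for $\wt\sQ_i(\sigma)$ and $M=\wt Q_i$ by \cite[Thm.~0.13]{Em2}, since the balanced maps are exactly those which factor through $\wt Q_i\otimes C_c^\infty(N_i,\sigma)$. Therefore
\begin{equation}\label{Eadj}
\Hom_G(\mathscr F(\Lambda),\Pi)=(\Lambda\otimes_{\cZ_i}\cM_i(M))^\vee\quad\text{for }(\mathscr F,M)=(\sA,V),\ (\sQ_i,Q_i),\ (\wt\sQ_i,\wt Q_i),
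\end{equation}
compatibly with the maps between these objects. By \eqref{Ealg} we get $\cM_i(V)=R_i/I$ and $\cM(V)=R_T/I$. In particular the dimension in (P) is $\dim R_0$.

\subsection{Supports}

Let $A=E[[\kappa_1,\dots,\kappa_n]]$. Let $\wt M(w)$ be the Verma module over $A$ of highest weight $w\cdot\lambda+\kappa$, and let $\wt M(w)^\vee$ be the dual Verma module over $A$. Define $\cM$ on them as the limit over the artinian quotients of $A$. By (P), the resulting modules are flat over $A$ and Cohen--Macaulay of dimension $\dim R_0+n$. Their reductions modulo $\kappa$ are $\cM(M(w))$ and $\cM(M(w)^\vee)$.

The two Verma modules become isomorphic over the fraction field of $A$. So there are maps between them in both directions whose composites are a non-zero element of $A$. By flatness, each of $\cM(\wt M(w))$ and $\cM(\wt M(w)^\vee)$ embeds in the other.

\begin{proposition}\label{Psupp}
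$\cM(\wt M(w))$ and $\cM(\wt M(w)^\vee)$ are finite $R_T$-modules. On the cyclic locus they are maximal Cohen--Macaulay $\co_{\bX_w}$-modules of rank one, on which $\kappa_j$ acts as the function $\kappa_j$.
\end{proposition}
\begin{proof}
It suffices to treat $\wt M(w)$. Let $\cE$ be the patched eigenvariety. It is reduced, and its Galois family is strictly trianguline of the tautological parameter $\delta$ at a dense set of points (\cite[\S3]{BHS1}, \cite[\S4.1.2]{D3}). The module $\cM(\wt M(w))$ is the sum of the completed stalks of the eigenvariety sheaf at the points $x$ over $\fm$ with $\delta_j=\phi_j'z^{h_{w^{-1}(j)}}$, for the various orderings $\underline\phi'$.

By \cite[Cor.~6.3.10]{KPX}, there is a proper birational map $\cE'\to\cE$, with $\cE'$ reduced, over which $D_{\mathrm{rig}}[1/t]$ has a filtration with graded pieces locally isomorphic to $\cR_{\cE'}(\delta_j)[1/t]$. Let $O$ be the completed local ring of $\cE'$ at a point over $x$. Applying $\omega$ over the artinian quotients of $O$ gives a flag in $D_R\otimes_RO$, stable by $\Phi$ and $\nu$. By Lemma \ref{LPhi}, these operators act on its graded pieces by the $u_j$ and the $\kappa_j$. Comparing Sen weights gives $\kappa_j=\nu_{w^{-1}(j)}$.

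At a generic point of $\Spec O$ the $\kappa_j$ are distinct, because $\cM(\wt M(w))$ is flat over $A$ and $\cE'\to\cE$ is birational. So the flag lies in $C_w$ at that point. Since $O$ is reduced, we get a map $\Spec O\to\bX_w$. Now $\widehat\co_{\cE,x}$ injects into the product of the rings $O$. Hence $\cM(\wt M(w))$ is killed by the kernel of
\[
R\widehat\otimes\cZ_T\widehat\otimes A\twoheadrightarrow R_T\lra H^0(\bX_w,\co),\qquad\kappa_j\mapsto\nu_{w^{-1}(j)}.
\]
On the cyclic locus $\bX_w$ is closed in $\Spec R_T$. As $\dim\bX_w=\dim R_0+n$, only the rank remains to be found.

We use induction on $\lg(w)$, with the argument on intervals of length two of \cite[\S5.3]{BHS2}. Since $\bX_w$ is normal, the rank is constant on each connected component. Each component meets the closed fibre, which lies in $\bY_w$. So it contains a generic point $\zeta$ of $\bY_w$. Let $l(y)$ be the length of $\cM(L(y))$ at $\zeta$. It vanishes unless $y\le w$, by what we have proved on supports. If $y\le w$ and $\lg(w)-\lg(y)\le2$, then $[M(y):L(y')]=1$ for $y\le y'\le w$, and (G3) gives
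\[
\mathrm{rank}_\zeta\,\cM(\wt M(y))=\sum_{y\le y'\le w}l(y').
\]
We must show that $l(w)=1$. For $w=e$ this follows from $\cM(V)=R_T/I$, which also gives $l(e)=0$ when $w\neq e$. If $\lg(w)=1$, then $1=l(e)+l(w)=l(w)$. If $\lg(w)\geq2$, choose an interval $\{y,y_1,y_2,w\}$ of length two. By induction
\[
1=l(y_1)+l(w)=l(y_2)+l(w)=l(y)+l(y_1)+l(y_2)+l(w),
\]
which forces $l(w)=1$.
\end{proof}

From now on we fix $i$, and put $\cC=\cM_i(L(s_i))$. For $i\geq2$ we put $\cC'=\cM_i(L(s_is_{i-1}))$.

\begin{corollary}\label{Csupp}
(1) On the cyclic locus, $\cC$ and $\cC'$ are maximal Cohen--Macaulay modules of rank one over $\co_{\bY}$ and $\co_{\bY'}$. Their supports are the images of $\bY$ and $\bY'$.

(2) Let $(w,w')$ be $(e,s_i)$, resp.\ $(s_i,s_is_{i-1})$. Let $M\in\co$ be a non-split extension of one of $L(w)$, $L(w')$ by the other. At every point of codimension at most one in $\bZ$, resp.\ $\bZ'$, the module $\cM_i(M)$ is free of rank one over the local ring of $\bY_0\cup\bY$, resp.\ $\bY\cup\bY'$.
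\end{corollary}
\begin{proof}
By faithful flatness we may work with $\cM$ in place of $\cM_i$.

(1) By Proposition \ref{Psupp}, the cycle of $\cM(M(w))$ is the pull-back of that of $\overline X_w$, all its generic points being cyclic. By (G1), the cycle of $\cM(L(y))$ is the pull-back of $\mathrm{CC}(y)$. Now use (G2) and the absence of embedded primes.

(2) A point of $\Spec R_T$ over the given one has codimension at most one in $\bZ_{w'}$. So its flag lies in a cell $C_y$ with $\lg(y)\le\lg(w)+2$. By (G3), $\bX_w$ is regular there, and the modules of Proposition \ref{Psupp} are free of rank one. Hence $\cM(M(w))$ and $\cM(M(w)^\vee)$ are both isomorphic to the local ring $O$ of $\overline\bX_w$.

The module $M$ is a quotient of $M(w)$ or a submodule of $M(w)^\vee$. By (P) and (1), $\cM(M)$ is the largest quotient without embedded primes, or the largest submodule, of $O$ supported on $\bY_w\cup\bY_{w'}$. If $r=1$ in (G3), this is $O$. If $r=2$, number the coordinates so that this union is $\xi_2=0$. We get $O/\xi_2$ or $x_2O\cong O/\xi_2$.
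\end{proof}

In (2), the union has local equation $x\xi=0$, where $x$ is an equation of $Z$ in $\Gr$, resp.\ of $Z'$ in $Z$. In a free module of rank one over it, the submodule supported on the first component is generated by $x$ times a generator.

\subsection{Exterior powers in parabolic Jacquet--Emerton modules}

Put $\cN=\cM_i(Q_i)$ and $\wt\cN=\cM_i(\wt Q_i)$. Since $\wt Q_i$ is a quotient of $\wt M(e)$, these are finite $R_i$-modules, and we have exact sequences
\[
0\to R_i/I\to\cN\to\cC\to0,\qquad0\to\cN\to\wt\cN\to R_i/I\to0 .
\]
Choose $\tilde1\in\wt\cN$ lifting $1$. Then $\epsilon\tilde1$ is the element $1\in R_i/I\subset\cN$.

\begin{theorem}\label{Tkey}
There is an isomorphism of $R_i$-modules $\cN/I\cN\cong\bL_i^*$ which sends $1$ to $p_i$, and sends $\tr(a\nu)\tilde1$ to $p_i\circ a$ for every $a\in\End_E(D)$.
\end{theorem}
\begin{proof}
\emph{Step 1: the map.} At the generic points of $\bY_0$ the inclusion $R_i/I\subset\cN$ is an equality. This gives a map $\mathrm{res}$ from $\cN$ to the rational functions on $\bY_0$, with $\mathrm{res}(1)=1$. At points of codimension one outside $\bZ$ we have $\cC=0$, so its values have no pole there. By Corollary \ref{Csupp}(2), at all points of codimension at most one in $\bZ$ its image generates $\co(\bZ)$. As $\bY_0$ is regular, Lemma \ref{Lvan}(1) gives
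\[
\mathrm{res}:\cN/I\cN\lra H^0(\bY_0,\co(\bZ))=\bL_i^*,\qquad1\mapsto p_i .
\]
Over the open cell, a point of $X_e$ satisfies $\nu=\sum_j\kappa_j\pr_j$, where the $\pr_j$ are the projectors for $D=\bigoplus_jF_j\cap H_{j-1}$. On $\wt Q_i$ we have $\kappa_j=\epsilon$ for $j\le i$, and $\kappa_j=0$ for $j>i$. So by Proposition \ref{Psupp}, $\nu=\epsilon\pr_F$ on $\wt\cN$ at the generic points of $\bY_0$. By \eqref{Eproj},
\[
\mathrm{res}\big(\tr(a\nu)\tilde1\big)=\tr(a\pr_F)=(p_i\circ a)/p_i .
\]
It remains to prove that $\mathrm{res}$ is bijective.

\emph{Step 2: a line bundle.} Let $\mathbf U$ be the set of cyclic points of $\wt\bY$ outside $\boldsymbol\Delta$. Its complement has codimension at least two in the regular scheme $\wt\bY$. It is also an open subset of the support of $\cC$, again with complement of codimension at least two. By Corollary \ref{Csupp}(1), $\cC$ is invertible on $\mathbf U$, so it extends to a line bundle $\wt\cC$ on $\wt\bY$. Since $\cC$ is Cohen--Macaulay,
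\[
\cC=H^0(\mathbf U,\cC)=H^0(\wt\bY,\wt\cC).
\]
On $\mathbf U\cap\wt\bZ$, $\mathrm{res}$ induces a map of line bundles $\cC|_{\bZ}\to\co(\bZ)|_{\bZ}$. By Step 1 it is onto in codimension one, hence an isomorphism. It therefore extends to an isomorphism
\begin{equation}\label{Eline}
\wt\cC|_{\wt\bZ}\cong\co(1)\otimes\co_{\wt\bZ}\Big(\sum_\zeta c_\zeta\boldsymbol\Delta_\zeta\Big),\qquad c_\zeta\in\Z .
\end{equation}
Here $\zeta$ runs through the generic points of $\bZ''$, and $\boldsymbol\Delta_\zeta$ is the component of $\boldsymbol\Delta$ over $\zeta$.

\emph{Step 3: $c_\zeta=0$.} The point $\zeta$ is cyclic. We localize $R_i$ at $\zeta$ and use Lemma \ref{LSegre}. Now $\co(1)$ is trivial, $\bZ'$ is a regular local scheme of dimension two, and $\bY'$ is regular and local. In particular $\cC'\cong\co_{\bY'}$.

The elements $s_i$ and $s_is_{i-1}$ differ by a simple reflection, so there is a non-split extension $0\to L(s_i)\to M\to L(s_is_{i-1})\to0$ in $\co$. It gives
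\begin{equation}\label{Erow}
0\lra\cC\lra\cM_i(M)\lra\cC'\lra0 .
\end{equation}
Lift a generator of $\cC'$ to $\cM_i(M)$. The lift defines a rational section $\psi$ of $\wt\cC$, which becomes regular after multiplication by the ideal of $\bY'$. So $\psi$ is a section of $\wt\cC(\boldsymbol\Theta)$. At every point of $\bZ'$ other than $\zeta$, the module $\cM_i(M)$ is free of rank one on $\bY\cup\bY'$ by Corollary \ref{Csupp}(2), and our lift generates it. Hence $\psi$ generates $\wt\cC(\boldsymbol\Theta)$ at these points.

Restrict $\psi$ to $\boldsymbol\Theta\cap\wt\bZ$, the blow-up of $\bZ'$ at $\zeta$, on which $\co(\boldsymbol\Theta)$ is trivial. By \eqref{Eline} we get a rational function, invertible on $\bZ'\setminus\{\zeta\}$, of order at least $-c_\zeta$ along the exceptional curve. A function invertible on the punctured spectrum of a two-dimensional regular local ring is a unit. So this order is $0$, and $c_\zeta\geq0$.

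For the opposite inequality, apply $\cM_i$ to the dual extension $M^\vee$, and then apply Grothendieck duality $\mathbb D$ for Cohen--Macaulay modules. We get
\[
0\lra\mathbb D\cC\lra\mathbb D\cM_i(M^\vee)\lra\mathbb D\cC'\lra0 .
\]
This sequence has all the properties of \eqref{Erow} that we used, because $x\xi=0$ is Gorenstein. The canonical bundle of $\wt Y$ is trivial, so the line bundle attached to $\mathbb D\cC$ is $\wt\cC^{-1}$. The same argument gives $-c_\zeta\geq0$.

\emph{Step 4: conclusion.} We now have $\wt\cC|_{\wt\bZ}\cong\co(1)$. The scheme $\wt\bY$ is proper over $R$, and $\cJ=I\co_{\wt\bY}$. By the theorem on formal functions and the vanishing in Lemma \ref{Lvan}(2), the map $\cC\to H^0(\wt\bZ,\co(1))$ is onto. Its kernel is $\cC^1$, where $\cC^m=H^0(\wt\bY,\cJ^m\wt\cC)$.

The second assertion of Lemma \ref{Lvan}(2) then gives $\cC^m=I^m\cC+\cC^{m+1}$ for all $m$. For large $m$ we have $\cC^m\subset I\cC$, since $\bigoplus_m\cC^m$ is finite over the Rees algebra of $I$. Hence $\cC^1=I\cC$. In the commutative diagram with exact rows
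\[
\begin{CD}
@. R_i/I @>>> \cN/I\cN @>>> \cC/I\cC @>>> 0\\
@. @VVV @V{\mathrm{res}}VV @VVV @.\\
0 @>>> H^0(\bY_0,\co) @>>> H^0(\bY_0,\co(\bZ)) @>>> H^0(\wt\bZ,\co(1)) @.
\end{CD}
\]
the outer vertical maps are therefore bijective. So the middle one is bijective too.
\end{proof}

\begin{corollary}\label{Crep}
For every finite length $\cZ_i$-module $\Lambda$, there are natural isomorphisms
\[
\Hom_G(\sQ_i(\Lambda),\Pi[\fm])\cong\Hom_{\cZ_i}(\Lambda,\Lambda_i),
\]
\[
\Hom_G(\sC_i(\Lambda),\Pi[\fm])\cong\{\gamma\in\Hom_{\cZ_i}(\Lambda,\Lambda_i):p_i\gamma=0\}.
\]
The map attached to $\gamma:\Lambda\to\Lambda_i$ restricts to $\iota_0\circ\sA(p_i\gamma)$ on $\sA(\Lambda)$.
\end{corollary}
\begin{proof}
By \eqref{Eadj} and Theorem \ref{Tkey}, the first group is dual to $\Lambda\otimes_{\cZ_i}\cN/\fm\cN=\Lambda\otimes_{\cZ_i}\Lambda_i^*$. The last assertion holds because $1$ corresponds to $p_i$. It implies the second isomorphism.
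\end{proof}

For example, let $D=\bigoplus_\phi\phi^{\oplus m_\phi}$ be semisimple. The simple $\cZ_i$-modules $\Lambda$ correspond to families of integers $0\le k_\phi\le m_\phi$ with sum $i$. The multiplicity of $\sC_i(\Lambda)$ in the socle of $\Pi[\fm]$ is $\prod_\phi\binom{m_\phi}{k_\phi}$ if $p_i$ vanishes on the corresponding isotypic part of $\Lambda_i$, and is one less otherwise.

\subsection{Surplus constituents and the main theorem}

\begin{theorem}\label{Tlg}
Let $\rho$ and $\fm$ be as above, and let $\rho'$ be any $n$-dimensional crystabelline representation with distinct Hodge--Tate weights. Then $\pi(\rho')$ embeds in $\Pi_\infty[\fm]$ if and only if $\rho'\cong\rho$.
\end{theorem}
\begin{proof}
By Proposition \ref{Psmooth}, $R$ is a power series ring in the entries of $\nu$ over a complete local subring $R^\flat\cong R_0$ which contains the entries of $\Phi$. Then
\[
\wt\cN=\cN\oplus(\cZ_i\otimes_\cZ R^\flat)\,\tilde1
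\]
as modules over $\cZ_i\otimes_\cZ R^\flat$. Consider the linear form on $\Lambda_i\otimes_{\cZ_i}\wt\cN$ which vanishes on the second summand, and on the first is given by the pairing between $\Lambda_i$ and $\cN/\fm\cN=\Lambda_i^*$. By \eqref{Eadj} it defines a map $j_i:\wt\sQ_i(\Lambda_i)\to\Pi$, killed by the maximal ideal of $R^\flat$.

The restriction of $j_i$ to $\sQ_i(\Lambda_i)$ corresponds to the identity of $\Lambda_i$ in Corollary \ref{Crep}. So its restriction to $\sA(\Lambda_i)$ is $\iota_0\otimes p_i$, and the $j_i$ glue to a map $j:\wt\pi(\rho)\to\Pi$. By the last assertion of Theorem \ref{Tkey}, for $a\in\End_E(D)$ the map $\tr(a\nu)\,j$ is the composite
\begin{equation}\label{Eact}
\wt\pi(\rho)\twoheadrightarrow\pa\otimes\bigoplus_i\Lambda_i\xrightarrow{\ \iota_0\otimes\tr(a\mu(-))\ }\Pi .
\end{equation}
The $\tr(a\nu)$ generate $I$. Hence $j$ maps $\pi(\rho)$ into $\Pi[\fm]$.

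We show that $j$ is injective. By \eqref{Ehom}, the only locally algebraic irreducible subrepresentation of $\wt\pi(\rho)$ is $\pa$, on which $j=\iota_0$. Any other irreducible subrepresentation lies in $\pi_1(\rho)$. By Corollary \ref{Cext} it lifts $\sC_i(\Lambda)$ for a simple submodule $\Lambda\subset\Lambda_i$, and $p_i|_\Lambda=0$. So it is the image of $\sQ_i(\Lambda)$, on which $j_i$ is non-zero by Corollary \ref{Crep}. Thus $\pi(\rho)\hookrightarrow\Pi[\fm]$.

Conversely, let $\iota:\pi(\rho')\hookrightarrow\Pi[\fm]$ be an embedding. The locally algebraic vectors show that $\rho'$ has the same weights and the same $\phi_j$ as $\rho$. After scaling, $\iota$ restricts to $\iota_0$. By Corollary \ref{Crep}, the composite $\sQ_i(\Lambda_i')\to\pi(\rho')\to\Pi[\fm]$ equals $j_i\circ\sQ_i(\gamma_i)$, for a $\cZ_i$-linear map $\gamma_i:\Lambda_i'\to\Lambda_i$ with $p_i\gamma_i=p_i'$.

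As $\iota$ is injective, $\sQ_i(\Ker\gamma_i)$ has zero image in $\pi(\rho')$. So $\gamma_i$ is injective, hence bijective. The $\gamma_i$ therefore induce an isomorphism $\gamma:\wt\pi(\rho')\to\wt\pi(\rho)$, and $j\gamma$ agrees with $\iota$ on $\pi_1(\rho')$. Their difference on $\pi(\rho')$ factors through $\pa\otimes\cK'$, so it is killed by $I$, by \eqref{Ealg}. Hence $I$ kills $j\gamma$ on $\pi(\rho')$. By \eqref{Eact}, this means that $(\oplus\gamma_i)(\cK')\subset\Ker\mu=\cK$. Lemma \ref{Lrec} gives $\rho'\cong\rho$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Tmain}(2) and \ref{Trep}]
Let $\rho$ be automorphic. Then $\widehat\pi(\rho)=\Pi_\infty[\fm]$ for a maximal ideal $\fm$, by \cite[Cor.~2.11]{CEGGPS}. The global residual representation is irreducible in this setting. So the base change of the automorphic representation to $\GL_n$ is cuspidal, and its component at our place has a Whittaker model. By \cite{Ca}, this component corresponds to $\bigoplus_j\phi_j$ with zero monodromy. The existence of a Whittaker model then says that Hypothesis \ref{H} holds. Moreover the classical forms give $\pa\subset\widehat\pi(\rho)$. Now apply Theorem \ref{Tlg} and Corollary \ref{Crep}.
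\end{proof}

\end{document}
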